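\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\TT{\mathbb{T}}
\def\PP{\mathbb{P}}
\def\Aff{\mathbb{A}}
\def\Bcal{\mathcal{B}}
\def\Ecal{\mathcal{E}}
\def\Gcal{\mathcal{G}}
\def\Ocal{\mathcal{O}}
\def\Ycal{\mathcal{Y}}
\def\Zcal{\mathcal{Z}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[Restriction to totally geodesic submanifolds]
{On the restriction of toral eigenfunctions to totally geodesic
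submanifolds of arbitrary direction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J50; Secondary 11P21, 11J97, 14E30, 60G15}

\begin{document}

\begin{abstract}
Huang and Zhang (\emph{Anal.\ PDE}, 2021) conjectured that a normalised
eigenfunction of frequency $\lambda$ on the $d$-dimensional torus has $L^2$
norm $O(\lambda^{m/2-1+\epsilon})$ on a submanifold of codimension $m\geq2$.
For totally geodesic submanifolds this was known when the direction is rational
or when $m\geq(d+3)/2$. We prove it for totally geodesic submanifolds of every
direction and codimension, on every flat torus. We do so by showing that only
$O(\lambda^\epsilon)$ lattice points on a sphere of radius $\lambda$ can lie
within unit distance of a two-dimensional plane, as conjectured by Zhang and
Zhu. The proof combines Vojta's height inequality, established in a recent
preprint of OpenAI, with a connectedness argument from birational geometry.
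\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq3$, let $\Lambda\subset\RR^d$ be a lattice with dual $\Lambda^*$, and
let $\TT=\RR^d/\Lambda^*$. For $\lambda\geq1$ we consider functions on $\TT$ of
the form
\begin{equation}\label{eq:f}
f(x)=\sum_{\mu\in\Ecal}a_\mu e^{2\pi i\mu\cdot x},
\qquad
\Ecal=\Ecal_\lambda=\{\mu\in\Lambda:\ \bigl||\mu|^2-\lambda^2\bigr|\leq1\}.
\end{equation}
These include all Laplace eigenfunctions of eigenvalue $4\pi^2\lambda^2$.

We are concerned with the size of $f$ on a submanifold $\Sigma$ of codimension
$m$. On a general compact manifold, Burq, G\'erard and Tzvetkov~\cite{BGT}
bounded the $L^2(\Sigma)$ norm of a normalised eigenfunction by
$O(\lambda^{1/4})$ if $m=1$ and by $O(\lambda^{(m-1)/2+\epsilon})$ if $m\geq2$.
Much more is expected on the square torus. Bourgain and Rudnick~\cite{BR}
conjectured a uniform bound for analytic hypersurfaces. For $m\geq2$, Huang and
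Zhang~\cite{HZ} conjectured (see also \cite[Conjecture~1.2]{ZhZhu}) that
\begin{equation}\label{eq:conj}
\|f\|_{L^2(\Sigma)}\ll\lambda^{m/2-1+\epsilon}\|f\|_{L^2(\TT)}.
\end{equation}

The paper \cite{HZ} is devoted to totally geodesic $\Sigma$, that is, to pieces
of affine subspaces, and it proves \eqref{eq:conj} when the subspace is
rational. Zhang and Zhu \cite[Theorem~1.3]{ZhZhu} recently proved
\eqref{eq:conj} for all smooth $\Sigma$ with $m\geq(d+3)/2$, and obtained
weaker exponents for totally geodesic $\Sigma$ of smaller codimension. For
$m=2$, where \eqref{eq:conj} predicts the exponent $0$, they have $1/3$ if
$d=3$ (as in \cite{HZ}) and $3/8$ if $d\geq4$. For $m=3$, where the prediction
is $1/2$, their exponents lie between $3/4$ and $13/16$. In particular,
\eqref{eq:conj} remained open for a line segment in the three-dimensional
torus.

Our main result settles the totally geodesic case.

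\begin{theorem}\label{thm:main}
Let $1\leq m\leq d-1$, and let $\Sigma\subset\TT$ be the image of a unit ball
in an affine subspace of $\RR^d$ of codimension $m$. Then every $f$ as in
\eqref{eq:f} satisfies
\[
\|f\|_{L^2(\Sigma)}\ll\lambda^{\epsilon}\bigl(1+\lambda^{m/2-1}\bigr)
\|f\|_{L^2(\TT)}
\]
for every $\epsilon>0$. The implied constant depends only on $\Lambda$ and
$\epsilon$.
\end{theorem}

On the square torus the exponent is sharp for every such $\Sigma$, see
\cite[Proposition~2.6]{ZhZhu}. The theorem comes from a statement about the
frequency set. For an affine subspace $\Pi\subseteq\RR^d$ define the
\emph{band}
\[
\Ecal(\Pi)=\{\mu\in\Ecal:\ \dist(\mu,\Pi)\leq1\}.
\]

\begin{theorem}\label{thm:band}
Let $\Pi\subseteq\RR^d$ be an affine subspace of dimension $m\geq2$. Then
\[
|\Ecal(\Pi)|\ll\lambda^{m-2+\epsilon}
\]
for every $\epsilon>0$. The implied constant depends only on $\Lambda$ and
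$\epsilon$.
\end{theorem}

For $\Lambda=\ZZ^d$ this proves \cite[Conjecture~2.4]{ZhZhu} for all $m\geq2$.
It also has a consequence for nodal sets. Let $\Zcal$ be the number of zeros,
on a fixed line segment in $\RR^3/\ZZ^3$, of the arithmetic random wave (the
standard Gaussian real eigenfunction) of eigenvalue $4\pi^2\lambda^2$.

\begin{corollary}\label{cor:var}
For a segment of any direction and $\lambda^2\not\equiv0,4,7\pmod 8$, we have
\[
\Var(\Zcal/\lambda)\ll\lambda^{-1+\epsilon}.
\]
\end{corollary}

Maffucci~\cite{Maf} proved this for rational directions. For general directions
he obtained $\lambda^{-2/7+\epsilon}$, and $\lambda^{-1/2+\epsilon}$ assuming
the conjecture of Bourgain and Rudnick on lattice points in caps.

All three statements rely on Vojta's height inequality
(Theorem~\ref{thm:vojta} below), which we quote from the preprint \cite{OAI}
and do not reprove. Our constants are ineffective. We do not obtain
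\eqref{eq:conj} for curved $\Sigma$, nor do we remove the factor
$\lambda^\epsilon$ when $m=1$.

Vojta's inequality was applied to toral eigenfunctions by L.~Zhang and
W.~Zhang~\cite{ZZ}, who bounded $L^p$ norms in dimension two. Like them we work
on fibre powers, a device that goes back to Caporaso, Harris and
Mazur~\cite{CHM}. We also follow Silverman~\cite{Sil} and McKinnon~\cite{McK}
in detecting congruent or nearby points on a blow-up. The main difficulty here
is that a rich band might be concentrated on a subvariety about which nothing
is known. We therefore need a lower bound for the log canonical height on
\emph{every} subvariety, and this is supplied by Lemma~\ref{lem:key}.

The proof of that lemma has to use that $|\mu|^2$ is definite, since a plane
section of a hyperboloid can contain a line. If $y_1,y_2$ are orthonormal
coordinates on a plane, the factorisation $y_1^2+y_2^2=u\bar u$ gives rise to
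two disjoint divisors that are exchanged by complex conjugation. If the
lemma failed, a certain connected, conjugation invariant set would lie in their
union, which is impossible.

\section{Restriction Norms and Lattice Points in Bands}

It suffices to prove Theorem~\ref{thm:band} for $m=2$. Indeed, inside the ball
of radius $2\lambda$, the unit neighbourhood of an $m$-plane is covered by the
unit neighbourhoods of $O(\lambda^{m-2})$ two-dimensional planes. We first
deduce the other results from Theorem~\ref{thm:band}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We argue as in \cite[Theorem~2.5]{ZhZhu}. Let $T$ be the linear subspace
parallel to $\Sigma$, and let $\pi$ be the orthogonal projection onto $T$.
Choose a Schwartz function $\psi\geq0$ on $T$ such that $\psi\geq1$ on the unit
ball and $\widehat\psi$ is supported in the unit ball. Then
\[
\int_\Sigma|f|^2
\leq\sum_{\mu,\mu'\in\Ecal}|a_\mu a_{\mu'}|\,|\widehat\psi(\pi(\mu'-\mu))|
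\ll\sum_{\mu\in\Ecal}|a_\mu|^2\,|\Ecal(\mu+T^\perp)|.
\]
Now apply Theorem~\ref{thm:band} to $\mu+T^\perp$ if $m\geq2$, and to a plane
containing this line if $m=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:var}]
Let $\alpha$ be the unit direction of the segment, and let
$\Ecal'=\{\mu\in\ZZ^3:|\mu|=\lambda\}$. The approximate Kac--Rice formula of
\cite{RWY}, in the form given in \cite[Proposition~2.4]{Maf}, yields
\[
\Var(\Zcal/\lambda)\ll\frac1{|\Ecal'|^2}\sum_{\mu,\mu'\in\Ecal'}
\frac{1}{1+|\alpha\cdot(\mu-\mu')|^2}.
\]
For fixed $\mu$, split the sum over $\mu'$ into unit bands orthogonal to
$\alpha$. By Theorem~\ref{thm:band} this sum is $O(\lambda^\epsilon)$. We
conclude by Siegel's bound $|\Ecal'|\gg\lambda^{1-\epsilon}$.
\end{proof}

\subsection{Integer parameters}

Fix a basis of $\Lambda$. For a two-dimensional plane $\Pi$, let
$S=S(\lambda,\Pi)\subset\ZZ^d$ be the set of coordinate vectors of the points
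of $\Ecal(\Pi)$. Thus $|\xi|\ll\lambda$ for $\xi\in S$.

We shall describe $S$ by the boundedness of a few rational functions. Introduce
variables $r$, $n$, $c=(c_3,\dots,c_d)$ and a $d\times d$ matrix of variables
$A$. Put $y=r^{-2}A\xi$, and define
\begin{equation}\label{eq:G}
\begin{split}
\Gcal_0&=\{\text{entries of }r^2A^{-1}\}\cup\{n/r^2,\ c_3/r,\dots,c_d/r\},\\
\Gcal(\xi)&=\Bigl\{\,\sum_{j=1}^dy_j^2-n,\ \ \frac{y_1^2}{r^2},\ \
\frac{y_2^2}{r^2},\ \ (y_3-c_3)^2,\dots,(y_d-c_d)^2\Bigr\}.
\end{split}
\end{equation}

\begin{lemma}\label{lem:param}
There is a constant $C_0=C_0(\Lambda)$ with the following property. If
$\lambda$ is large and $S$ is non-empty, then there are integer values of
$r,n,c,A$, of size $O(\lambda^2)$ and with $r\det A\neq0$, such that
$|g|\leq C_0$ for all $\xi\in S$ and all $g\in\Gcal_0\cup\Gcal(\xi)$.
\end{lemma}

\begin{proof}
Choose orthonormal coordinates on $\RR^d$ such that the last $d-2$ of them are
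constant on $\Pi$. In these coordinates the lattice point corresponding to
$\xi$ is $A_0\xi$, where $A_0$ and $A_0^{-1}$ are bounded in terms of
$\Lambda$. Take $r=\lceil\lambda\rceil$ and $n=\lfloor\lambda^2\rfloor$. Let
$A$ be an integer matrix nearest to $r^2A_0$, and let $c_j$ be an integer
nearest to the value of the $j$-th coordinate on $\Pi$. Since $S$ is non-empty,
$c_j\ll\lambda$. For $\xi\in S$ we have $y=A_0\xi+O(1/\lambda)$, and all the
bounds follow.
\end{proof}

\section{Proof of Theorem \ref{thm:band}}

The proof in this section uses one geometric statement, Lemma~\ref{lem:key},
whose proof is postponed to sections~\ref{sec:key} and~\ref{sec:conn}.

\subsection{Heights}

We abbreviate ``simple normal crossings'' to snc. The components of an snc
divisor are smooth. For a divisor $D$ on a smooth projective variety over
$\QQ$ we write $h_D=\sum_vh_{D,v}$ for the logarithmic height and its local
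parts, and $h_D^{\mathrm{fin}}$ for the sum over the finite places. If $D$ is
effective, then $h_D$ is bounded below off its support.

The following inequality is a special case of Vojta's conjecture
\cite[Conjecture~2.3]{Voj}, which is proved in \cite[Theorem~A]{OAI}. We need
only rational points, and we do not need the counting function to be truncated.

\begin{theorem}[Vojta's inequality]\label{thm:vojta}
Let $Y$ be a smooth, geometrically irreducible, projective variety over $\QQ$.
Let $D$ be an snc divisor and $L$ a big divisor on $Y$. Then
\[
h_{K_Y+D}(w)\leq h_D^{\mathrm{fin}}(w)+h_L(w)+O(1)
\]
for all $w\in Y(\QQ)$ outside a proper Zariski closed subset.
\end{theorem}

For a finite set $\Psi$ of rational functions on a smooth variety, let
$(\Psi)_\infty$ be the least effective divisor such that
$\dv g+(\Psi)_\infty\geq0$ for all non-zero $g\in\Psi$. We say that $\Psi$ is
\emph{resolved} if the map $[1:\Psi]$ to projective space is a morphism. In
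that case $(\Psi)_\infty$ is the pull-back of the hyperplane at infinity. It is
then base point free, and its local heights may be taken to be
$\log\max(1,\max_{g\in\Psi}|g|_v)$.

Let $b$ denote the coordinates of an affine space $\Aff^P$. They consist of
$r,n,c,A$ and possibly some further variables. On $\Aff^P\times(\Aff^d)^k$ we
use the coordinates $b$ and $\Xi=(\xi^{(1)},\dots,\xi^{(k)})$, and we put
\[
\Gcal=\Gcal_0\cup\Gcal(\xi^{(1)})\cup\dots\cup\Gcal(\xi^{(k)}).
\]
Let $U\subset\Aff^P\times(\Aff^d)^k$ be a smooth, geometrically irreducible,
locally closed subvariety over $\QQ$. Assume that $r\det A$ has no zero on $U$,
and that the generic fibre of $b$ on $U$ has positive dimension. By resolution
of singularities there is a smooth projective compactification $Y$ of $U$ over
$\QQ$ such that $Y\setminus U$ is an snc divisor and $b$, $\Xi$, $\Gcal$ are
resolved. We set
\begin{equation}\label{eq:divs}
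H_0=(b)_\infty,\qquad H=(\Xi)_\infty,\qquad J=(\Gcal)_\infty,\qquad
D=(H_0+H)_{\mathrm{red}}.
\end{equation}

\begin{lemma}\label{lem:key}
There is a $\QQ$-divisor
\[
\Gamma\sim_\QQ K_Y+D+(P+1)H_0+H,
\]
defined over $\QQ$, such that every prime divisor with negative coefficient in
$\Gamma$ is a component of $H$ all of whose real points lie on $J$.
\end{lemma}

What matters is that the coefficients of $H_0$ and $H$ do not depend on $k$.
In terms of heights, the lemma gives the following.

\begin{lemma}\label{lem:lower}
Let $w\in U(\QQ)$ have integer coordinates of absolute value at most $B\geq2$.
Suppose that $|g(w)|\leq C_0$ for all $g\in\Gcal$ and that $w$ is not in the
support of $\Gamma$. Then
\[
h_{K_Y+D}(w)\geq-(P+2)\log B-O(1),
\]
with $O(1)$ independent of $w$ and $B$.
\end{lemma}

\begin{proof}
Let $E$ have negative coefficient in $\Gamma$. Since $E\leq H$ and $w$ has
integer coordinates, $h_E^{\mathrm{fin}}(w)=O(1)$. The inequalities
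$|g|\leq C_0$, $g\in\Gcal$, define a compact subset of $Y(\RR)$ that is
disjoint from $J$, and hence from $E$. Therefore $h_{E,\infty}(w)=O(1)$ as
well. It follows that $h_\Gamma(w)\geq-O(1)$. Finally, $h_{H_0}(w)$ and
$h_H(w)$ are at most $\log B$.
\end{proof}

\subsection{An algebraic family}

We prove the following assertion by induction on $\nu$. It is trivial for
$\nu=0$, and for $\nu=d$ it gives Theorem~\ref{thm:band}.
\begin{quote}
$(*)_\nu$\quad For all $e\geq1$ and $\epsilon>0$ we have
$|S(\lambda,\Pi)\cap V|\ll_{e,\epsilon}\lambda^\epsilon$, uniformly in the
plane $\Pi$ and in the irreducible variety $V\subseteq\CC^d$ of dimension at
most $\nu$ and degree at most $e$.
\end{quote}
Suppose that $(*)_{\nu-1}$ holds and $(*)_\nu$ fails. Then there are $e$ and
$\eta>0$, and a sequence of triples $(\lambda,S,V)$ with $\lambda\to\infty$,
such that $V$ is irreducible of dimension $\nu$ and degree at most $e$, and
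\[
|S\cap V|\geq\lambda^\eta.
\]
We suppress the index of the sequence, take $\lambda$ large, and pass to
subsequences when convenient. By B\'ezout's theorem and $(*)_{\nu-1}$,
\begin{equation}\label{eq:few}
\parbox{0.82\linewidth}{a polynomial of bounded degree that does not vanish
identically on $V$ has $O(\lambda^{\eta/4})$ zeros in $S\cap V$.}
\end{equation}

After reordering the basis of $\Lambda$, the coordinates $\xi_1,\dots,\xi_\nu$
are algebraically independent on $V$. For $\nu<j\leq d$ let
$f_j\in\CC[\xi_1,\dots,\xi_\nu,\xi_j]$ be the irreducible polynomial that
vanishes on $V$. Its degree is at most $e$. By \eqref{eq:few}, a polynomial in
these variables of degree at most $\deg f_j$ that vanishes on $S\cap V$ is a
scalar multiple of $f_j$. So $f_j$ spans the solution space of a linear system
in a bounded number of unknowns, with integer coefficients of size
$\lambda^{O(1)}$. By Cramer's rule we may assume that $f_j$ has integer
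coefficients of size $\lambda^{O(1)}$. The polynomial
\[
\delta=\prod_{\nu<j\leq d}\frac{\partial f_j}{\partial\xi_j}
\]
does not vanish identically on $V$. (If $\nu=d$, there are no $f_j$ and
$\delta=1$.)

Let $b\in\ZZ^P$ consist of the parameters from Lemma~\ref{lem:param} and the
coefficients of the $f_j$, regarded as polynomials of degree at most $e$. The
number $P$ is fixed. There is also a fixed $C$ such that the coordinates of $b$
and of the points of $S$ are at most $\lambda^C$ in absolute value.

Let $\Bcal\subseteq\Aff^P$ be a minimal Zariski closed set over $\QQ$ that
contains infinitely many terms of the sequence $b$, and discard the other
terms. Then $\Bcal$ is irreducible, and each of its proper closed subsets
contains only finitely many terms. Choose an integer polynomial $\theta$,
divisible by $r\det A$, such that $\Bcal^\circ=\Bcal\cap\{\theta\neq0\}$ is
non-empty and smooth. Viewing $f_j$ and $\delta$ as polynomials in $(b,\xi)$,
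define
\[
X=\{(b,\xi)\in\Bcal^\circ\times\Aff^d:\
f_{\nu+1}=\dots=f_d=0,\ \delta\neq0\}.
\]
By the Jacobian criterion, $X$ is smooth over $\Bcal^\circ$ of relative
dimension $\nu$.

\subsection{Congruent points}

Put $\sigma=\eta/(3d)$.

\begin{lemma}\label{lem:prime}
There are a prime $\ell\geq\lambda^\sigma$ and a set $S'\subseteq S\cap V$ with
$|S'|\geq\lambda^{\eta/2}$ such that the points of $S'$ are congruent to each
other modulo $\ell$, and $\ell\nmid\theta(b)\delta(b,\xi)$ for all $\xi\in S'$.
\end{lemma}

\begin{proof}
By \eqref{eq:few}, the integer $\theta(b)\delta(b,\xi)$ is non-zero for at
least $\lambda^\eta/2$ points $\xi\in S\cap V$. It has size $\lambda^{O(1)}$,
so it has $O(1)$ prime factors in $[\lambda^\sigma,2\lambda^\sigma]$. The
number of primes in this interval tends to infinity. Hence one of them, $\ell$,
fails to divide it for at least $\lambda^\eta/4$ points. Some residue class
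modulo $\ell$ contains at least $\lambda^\eta/(4\ell^d)\geq\lambda^{\eta/2}$ of
these points.
\end{proof}

We now fix an integer $k\geq3$ so large that
\begin{equation}\label{eq:k}
\bigl((k-1)\nu-1\bigr)\sigma>(P+4)C.
\end{equation}
The $k$-th fibre power of $X$ over $\Bcal^\circ$ is smooth of pure dimension
$\dim\Bcal+k\nu$. The irreducible set $\{b\}\times(V\cap\{\delta\neq0\})^k$
lies in one of its geometric components, $U$ say, and we may assume that $U$ is
the same along the sequence. The components are disjoint and $U$ has a rational
point, so $U$ is defined over $\QQ$.

\begin{lemma}\label{lem:dense}
Let $Z$ be a proper closed subset of $U$ defined over $\QQ$. If $\lambda$ is
large, then $\{b\}\times(S')^k$ is not contained in $Z$.
\end{lemma}

\begin{proof}
We have $\dim Z<\dim\Bcal+k\nu$. So the fibres of $Z$ have dimension less than
$k\nu$ over a dense open subset of $\Bcal$, and this subset contains $b$ when
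$\lambda$ is large. Hence one of a fixed finite set of equations for $Z$ does
not vanish identically on $\{b\}\times V^k$. By \eqref{eq:few} we can
substitute points of $S'$ for $\xi^{(1)},\dots,\xi^{(k)}$, one at a time, so
that at each step the polynomial does not vanish identically on the remaining
factors $V$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:band}}

Let $Y$ be a compactification of $U$ as above, with the divisors
\eqref{eq:divs}. Consider the diagonal
\[
\Delta=\{\xi^{(1)}=\dots=\xi^{(k)}\}\subset U.
\]
As a scheme it is isomorphic to a union of components of $X$, so it is smooth
of codimension $(k-1)\nu$. Let $\widetilde Y$ be a smooth projective
compactification of the blow-up of $U$ along $\Delta$, with snc boundary, such
that the natural map $\tau:\widetilde Y\to Y$ is a morphism. Let $\widetilde E$
be the closure of the exceptional divisor, and let
$\widetilde D=(\tau^*D)_{\mathrm{red}}$. Logarithmic forms pull back to
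logarithmic forms, and the discrepancy of a smooth blow-up is the codimension
minus one. Therefore
\begin{equation}\label{eq:ram}
K_{\widetilde Y}+\widetilde D=\tau^*(K_Y+D)+R,
\qquad R\geq\bigl((k-1)\nu-1\bigr)\widetilde E.
\end{equation}

Apply Theorem~\ref{thm:vojta} to $(\widetilde Y,\widetilde D)$ and the big
divisor $\tau^*(H_0+H)$. By Lemma~\ref{lem:dense} we can choose
$w\in\{b\}\times(S')^k$ outside $\Delta$, the support of $\Gamma$, and the
image of the exceptional set in that theorem. We regard $w$ also as a point of
$\widetilde Y$. Its coordinates are integers, so
$h^{\mathrm{fin}}_{\widetilde D}(w)=O(1)$, and we obtain
\begin{equation}\label{eq:upper}
h_{K_{\widetilde Y}+\widetilde D}(w)\leq2C\log\lambda+O(1).
\end{equation}

For the lower bound, spread $U$, $\Delta$ and $\widetilde Y$ out over $\ZZ$
with finitely many primes inverted. The prime $\ell$ is not among these when
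$\lambda$ is large. The coordinate ring of $U$ is generated by $b$, $\Xi$ and
the inverse of $\theta(b)\prod_j\delta(b,\xi^{(j)})$. So by
Lemma~\ref{lem:prime}, $w$ is a $\ZZ_\ell$-point of $U$ whose reduction lies on
$\Delta$. Its lift to the blow-up then meets $\widetilde E$ modulo $\ell$,
which gives
\[
h_{\widetilde E}(w)\geq\log\ell-O(1)\geq\sigma\log\lambda-O(1).
\]
Combining this with \eqref{eq:ram} and Lemmas~\ref{lem:param}
and~\ref{lem:lower}, we find
\[
h_{K_{\widetilde Y}+\widetilde D}(w)\geq
\Bigl(\bigl((k-1)\nu-1\bigr)\sigma-(P+2)C\Bigr)\log\lambda-O(1).
\]
By \eqref{eq:k} this contradicts \eqref{eq:upper} as $\lambda\to\infty$. Hence
$(*)_\nu$ holds, and Theorem~\ref{thm:band} follows once
Lemma~\ref{lem:key} is proved.

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}

We construct $\Gamma$ from a pluricanonical form that grows as slowly as
possible in the variables $\Xi$. We use three known results on complex
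projective varieties.

\begin{enumerate}
\item[(A)] \cite[Theorem~D]{BCHM} If $X$ is smooth, $(X,\Delta)$ is klt,
$\Delta$ is big and $K_X+\Delta$ is pseudo-effective, then $K_X+\Delta$ is
$\RR$-linearly equivalent to an effective divisor.
\item[(B)] \cite[\S1]{PS} Let $(X,\Delta)$ be log canonical with
$q(K_X+\Delta)$ Cartier, let $\pi:X\to X'$ be a morphism, and let $\mathcal L$
be an ample and globally generated line bundle on $X'$. Then
$\pi_*\Ocal(q(K_X+\Delta))\otimes\mathcal L^{l}$ is globally generated for
$l\geq q(\dim X'+1)$.
\item[(C)] \cite[Theorem~2.1.33]{Laz} An effective divisor on a normal variety
has Iitaka dimension zero on the very general fibre of its Iitaka fibration.
\end{enumerate}

We also apply them over finitely generated fields of characteristic zero, by
embedding these in $\CC$. This is harmless, since spaces of sections commute
with field extension. We write $\ord_EL$ for the coefficient of a prime divisor
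$E$ in a $\QQ$-divisor $L$.

\subsection{A form of minimal growth}

Let $Y_b$ be the generic fibre of the morphism $[1:b]$ from $Y$ onto its image
in $\PP^P$. We regard it as a variety over the algebraic closure of $\QQ(b)$ in
$\QQ(Y)$, so that it is smooth and geometrically irreducible. On $Y_b$ the
divisor $H$ is big and base point free, and $D=H_{\mathrm{red}}$.

For rational $t>0$ we have $D+tH\sim_\QQ D+(t/l)H'$, where $l$ is large and
$H'\in|lH|$ is general. The latter is a log canonical boundary on $Y$. Thus (B)
gives the following:
\begin{equation}\label{eq:PS}
\parbox{0.82\linewidth}{if a multiple of $K_Y+D+tH$ has a non-zero section on
$Y_b$, then a multiple of $K_Y+D+tH+(P+1)H_0$ has a non-zero section on $Y$.}
\end{equation}
As in the work of Batyrev and Manin~\cite{BM}, let
\[
a=\inf\{t\geq0:\ K_Y+D+tH\text{ is pseudo-effective on }Y_b\}.
\]
If $a<1$, then $K_Y+D+H$ is big on $Y_b$. By \eqref{eq:PS} we can take $\Gamma$
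effective, and we are done. We assume from now on that $a\geq1$.

On $Y_b$ we have $D+aH\sim_\RR(D-\epsilon H)+\frac{a+\epsilon}{l}H'$, and this
is a big klt boundary if $\epsilon>0$ is small and $l$ is large. By (A) there
are rational functions $\phi_i$ on the geometric fibre such that the inequality
\[
K_{Y_b}+D+tH+\sum_i\alpha_i\dv\phi_i\geq0
\]
has a real solution $(t,\alpha)$ with $t=a$. Its solutions with $t\geq0$ form a
rational polyhedron, on which the minimum of $t$ is $a$. Hence $a$ is rational,
and the minimum is attained at a rational point. So \eqref{eq:PS} applies with
$t=a$. We obtain a non-zero rational $q$-canonical form $\omega$ on $Y$,
defined over $\QQ$, such that
\begin{equation}\label{eq:omega}
G+(P+1)H_0\geq0,\qquad\text{where}\quad
G=\Omega+D+aH,\quad\Omega=\tfrac1q\dv\omega.
\end{equation}
By the minimality of $a$, the effective divisor $G|_{Y_b}$ is not big.

We take $\Gamma=\Omega+D+(P+1)H_0+H$. By \eqref{eq:omega}, only components of
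$H$ can have negative coefficient in $\Gamma$. Suppose that a component of $H$
has a real point outside $J$. Since it is smooth, exactly one of its geometric
components passes through this point. Call it $E$. Then $E$ is defined over
$\RR$ and is not contained in $J$. It remains to prove that
\begin{equation}\label{eq:goal}
1+\ord_E\Omega+(P+1)\ord_EH_0\geq0.
\end{equation}

\subsection{Localisation}

We may replace $Y$ by a smooth projective birational model dominating it, on
which $D=(H_0+H)_{\mathrm{red}}$ is again snc, and $E$ by its strict transform.
As in \eqref{eq:ram}, the new $G$ is the pull-back of the old one plus an
effective exceptional divisor. So \eqref{eq:omega} remains true, the sections
of the multiples of $G|_{Y_b}$ are unchanged, and \eqref{eq:goal} is
unaffected.

Let $K\subset\QQ(Y)$ be the function field of the base of the Iitaka fibration
of $G|_{Y_b}$. It contains $\QQ(b)$ and is algebraically closed in $\QQ(Y)$.
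Since $G|_{Y_b}$ is not big, $K\neq\QQ(Y)$.

The functions in $\Gcal$ have no pole along $E$. If $r$ had no pole along $E$
either, then by \eqref{eq:G} the same would be true of $y$ and of
$\xi=r^2A^{-1}y$, for each of the $k$ points. This is impossible, as $E$ lies
in $H$. Hence $\ord_E$ is non-trivial on the compositum $K\RR$. By Abhyankar's
inequality and Zariski's lemma \cite[Lemma~2.45]{KM}, its restriction to $K\RR$
is a multiple of a divisorial valuation.

Passing to higher models over $\RR$, we obtain a morphism $\rho:Y\to W$ of
smooth projective varieties with $\RR(W)=K\RR$, such that $E$ dominates a prime
divisor $Q$ of $W$. Since $E$ is geometrically irreducible, so is $Q$. Let
$u_j$ and $\bar u_j$ be the functions $y_1+iy_2$ and $y_1-iy_2$ formed from the
point $\xi^{(j)}$, and put
\[
\Psi_{-1}=\bigcup_{j=1}^k\Gcal(\xi^{(j)}),\qquad
\Psi_0=\Psi_{-1}\cup\{r^2\},\qquad
\Psi_j=\Psi_{j-1}\cup\{u_j^2,\bar u_j^2\}\quad(1\leq j\leq k).
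\]
We choose the real model $Y$ so that, over $\CC$, every subset of $\Psi_k$ is
resolved and the union of the supports of $\Omega$, $D$ and $\rho^*Q$ is snc.

Let $\mathfrak o$ be the local ring of $W_\CC$ at the generic point of $Q$. It
is a discrete valuation ring. From now on we work on
\[
\Ycal=Y_\CC\times_{W_\CC}\Spec\mathfrak o,
\]
on which complex conjugation acts. Let $F=\rho^*Q$ be the special fibre. We
call its components \emph{vertical}, and all other prime divisors
\emph{horizontal}. The divisor $E$ is vertical. Since $\QQ(b)\subseteq K$, we
have $\Gcal_0\subset\mathfrak o$, and $H_0=sF$ for some integer $s\geq0$. The
generic fibre of $\Ycal$ is geometrically irreducible of positive dimension,
$H$ is big on it, and by (C),
\begin{equation}\label{eq:rigid}
\text{on the generic fibre of $\Ycal$, the divisor $G$ is effective of Iitaka
dimension $0$.}
\end{equation}

\subsection{Thresholds}

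Put $L_j=\frac12(\Psi_j)_\infty$ on $\Ycal$. These divisors increase with $j$
and are invariant under conjugation. The elements of $\Psi_j$ are polynomials
of degree at most two in $\Xi$ over $\CC(b)$, and they include the squares of a
full system of affine coordinates. Therefore $L_j$ has the same horizontal part
as $H$. In particular $L_j$ is nef and big over $\mathfrak o$.

For each of the $k$ points we have the identities
\[
y_l=(y_l-c_l)+\frac{c_l}{r}\,r\quad(l\geq3),\qquad
y_1^2+y_2^2=\Bigl(\sum_{l=1}^dy_l^2-n\Bigr)+\frac n{r^2}\,r^2
-\sum_{l=3}^dy_l^2 .
\]
As $\Gcal_0\subset\mathfrak o$, the first shows that the poles of
$y_3,\dots,y_d$ are bounded by $L_0$. The second then gives
\begin{equation}\label{eq:norm}
(u_j\bar u_j)_\infty\leq(\Psi_0)_\infty\qquad(1\leq j\leq k).
\end{equation}
The poles of $y_1$ and $y_2$ are bounded by $L_k$. Since $\xi=r^2A^{-1}y$, we
also obtain
\begin{equation}\label{eq:LH}
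H\leq L_k.
\end{equation}

For a $\QQ$-divisor $L$ on $\Ycal$ define
\begin{equation}\label{eq:gamma}
\gamma(L)=\min_{E'\text{ vertical}}\frac{1+\ord_{E'}(\Omega+L)}{\ord_{E'}F}.
\end{equation}

\begin{lemma}\label{lem:equal}
We have $\gamma(aL_{-1})=\gamma(aL_0)=\dots=\gamma(aL_k)$.
\end{lemma}

This is proved in the next section. Since $\ord_EL_{-1}=0$, it follows from
Lemma~\ref{lem:equal}, \eqref{eq:LH} and \eqref{eq:omega} that
\[
\frac{1+\ord_E\Omega}{\ord_EF}\geq\gamma(aL_{-1})=\gamma(aL_k)\geq\gamma(aH)
\geq-(P+1)s.
\]
As $H_0=sF$, this is \eqref{eq:goal}, and Lemma~\ref{lem:key} follows.

\section{Connectedness}\label{sec:conn}

We keep the notation of section~\ref{sec:key}. The next lemma is a version of
the connectedness principle of Shokurov and Koll\'ar, and we follow its usual
proof, see \cite[Theorem~5.48]{KM}. Condition \eqref{eq:rigid} takes the place
of the exceptionality hypothesis made there.

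\begin{lemma}\label{lem:conn}
Let $L$ be one of the $L_j$. Let $t\geq a$ be a rational number such that
$(t-a)\ord_{E'}H\leq1$ for all horizontal $E'$, and put
\[
\Theta=\Omega+tL-\gamma(tL)F.
\]
Then all coefficients of $\Theta$ are at least $-1$, and the union $N$ of the
prime divisors with coefficient $-1$ is connected. The vertical components of
$N$ are those at which the minimum defining $\gamma(tL)$ is attained. The
horizontal components of $N$ lie in $H$, and they exist if and only if $t=a$.
\end{lemma}

\begin{proof}
The assertions about vertical divisors follow from \eqref{eq:gamma}. The
horizontal part of $\Theta$ is that of
\begin{equation}\label{eq:hor}
G-D+(t-a)H.
\end{equation}
On the generic fibre $G\geq0$ and $D=H_{\mathrm{red}}$. So the horizontal
coefficients are at least $-1$, with equality exactly when $t=a$ and the
divisor is a component of $H$ that does not occur in $G$. Such a component
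exists, since otherwise $G$ would be big on the generic fibre, contrary to
\eqref{eq:rigid}.

Write $\lceil\Theta\rceil=M-N$, where $M$ is effective and has no component in
common with $N$. The divisor $F$ is principal, so $\Theta-K_\Ycal\sim_\QQ tL$
is nef and big over $\mathfrak o$. Moreover $\Theta$ has snc support. The
relative Kawamata--Viehweg vanishing theorem \cite[Theorem~1-2-3]{KMM} gives
$H^1(\Ycal,\Ocal(M-N))=0$. Hence the restriction map
\begin{equation}\label{eq:onto}
H^0(\Ycal,\Ocal(M))\longrightarrow H^0(N,\Ocal(M)|_N)
\end{equation}
is surjective.

By \eqref{eq:hor} and the condition on $t$, every horizontal component of $M$
occurs in $G$. So \eqref{eq:rigid} shows that the left side of \eqref{eq:onto},
which is a finitely generated torsion-free $\mathfrak o$-module, has rank one.
The right side is therefore a quotient of the local ring $\mathfrak o$, and is
an indecomposable module. On the other hand, each connected component of $N$
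contributes a non-zero direct summand, because the canonical section of
$\Ocal(M)$ does not vanish identically on it. Thus $N$ is connected.
\end{proof}

We need one more observation about polar divisors. Let $\Psi$ be resolved and
let $x\in\Ycal$. Then there is $g\in\Psi\cup\{1\}$ such that $g'/g$ is regular
at $x$ for all $g'\in\Psi\cup\{1\}$. We say that $g$ \emph{dominates} $\Psi$ at
$x$. In this case $1/g$ is a local equation for $(\Psi)_\infty$. Suppose that
$\Psi\cup\{\phi\}$ is also resolved, and that $x$ lies on the effective divisor
$(\Psi\cup\{\phi\})_\infty-(\Psi)_\infty$. Then no element of $\Psi\cup\{1\}$
dominates $\Psi\cup\{\phi\}$ at $x$, and so
\begin{equation}\label{eq:dom}
\text{$\phi$ dominates $\Psi\cup\{\phi\}$ at $x$, and $g/\phi$ vanishes at $x$.}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:equal}]
Let $0\leq j\leq k$. Since $L_{j-1}\leq L_j$, we have
$\gamma(aL_{j-1})\leq\gamma(aL_j)$. To prove equality, it suffices to find a
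vertical divisor that attains the minimum defining $\gamma(aL_{j-1})$ and does
not occur in $L_j-L_{j-1}$.

First let $j=0$. Apply Lemma~\ref{lem:conn} with $L=L_{-1}$ and $t=a$. The
connected set $N$ has both vertical and horizontal components. So some vertical
component $E_1$ meets some horizontal component $E_2$, say at the point $x$.
Suppose that $E_1$ occurs in $L_0-L_{-1}$. Then by \eqref{eq:dom}, $r^{-2}$ is
a local equation for $2L_0$ at $x$. Since $r\in K$, no horizontal component of
$L_0$ passes through $x$. But $E_2$ is such a component, because it lies in
$H$. Hence $E_1$ is the required divisor.

Now let $j\geq1$. Apply Lemma~\ref{lem:conn} with $L=L_{j-1}$ and $t>a$, so
that $N$ is vertical. There are only finitely many vertical divisors. So if $t$
is close enough to $a$, every component of $N$ also attains the minimum
defining $\gamma(aL_{j-1})$. The set $N$ is non-empty and connected. It is also
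invariant under conjugation, because $\Omega$, $L_{j-1}$ and $F$ are. Put
\[
J_+=(\Psi_{j-1}\cup\{u_j^2\})_\infty-(\Psi_{j-1})_\infty,\qquad
J_-=(\Psi_{j-1}\cup\{\bar u_j^2\})_\infty-(\Psi_{j-1})_\infty.
\]
Conjugation exchanges $J_+$ and $J_-$, and the union of their supports is the
support of $L_j-L_{j-1}$.

We claim that $J_+$ and $J_-$ are disjoint. Suppose that $x$ lies on both, and
let $g$ dominate $\Psi_{j-1}$ at $x$. By \eqref{eq:dom}, both $g/u_j^2$ and
$g/\bar u_j^2$ vanish at $x$, and hence so does their product
$(g/(u_j\bar u_j))^2$. But $u_j\bar u_j/g$ is regular at $x$ by
\eqref{eq:norm}. This contradiction proves the claim.

If $N$ were contained in $J_+\cup J_-$, then by connectedness it would lie in
one of the two, and by conjugation in the other as well. This is impossible. So
some component of $N$ does not occur in $L_j-L_{j-1}$, as required.
\end{proof}

\end{document}
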